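\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Is}{I^\#}
\newcommand{\SHI}{\mathit{SHI}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{Im}}

\title{Instanton homology, immersed curves, and incompressible tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the framed instanton homology of every toroidal rational homology 3-sphere has dimension at least five, as conjectured by Baldwin and Sivek. We extend their lower bound for splices to knots in arbitrary homology spheres, and under their original hypothesis we replace it by the optimal bound. It follows that a toroidal 3-manifold whose first homology has order at most four admits an irreducible $SU(2)$-representation. The main tool is a pairing theorem for an immersed curve invariant built from sutured instanton homology.
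\end{abstract}

\maketitle

\section{Introduction}

Framed instanton homology turns topological information about a 3-manifold into representations of its fundamental group. A rational homology sphere $Y$ satisfies $\dim\Is(Y)\geq|H_1(Y)|$, and is called an \emph{instanton $L$-space} if equality holds. When $H_1(Y)$ is small, strict inequality forces $\pi_1(Y)$ to have an irreducible $SU(2)$-representation \cite{bs-stein}. One would therefore like to know how much an incompressible torus contributes to $\Is(Y)$.

Baldwin and Sivek \cite{bs-splice} considered the \emph{splice} $C$ of nontrivial knots $\alpha\subset A$ and $\beta\subset B$ in homology spheres, in which the meridian of each knot is glued to the Seifert longitude of the other. Write
\[ k_\alpha=\dim\KHI(A,\alpha,g(\alpha)),\qquad k_\beta=\dim\KHI(B,\beta,g(\beta)), \]
both of which are positive. They proved that $\dim\Is(C)\geq 4k_\alpha k_\beta+1\geq5$ provided that $A$ and $B$ are instanton $L$-spaces. They conjectured that the bound of five holds for all toroidal rational homology spheres \cite[Conjecture 1.4]{bs-splice}. We prove this conjecture.

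\begin{theorem}\label{thm:main}
Every toroidal rational homology 3-sphere $Y$ satisfies \[\dim\Is(Y)\geq5.\] Equality is attained both by a homology sphere and by an instanton $L$-space.
\end{theorem}

For splices we remove the $L$-space hypothesis, and we find the best possible bound when it does hold.

\begin{theorem}\label{thm:splice}
Let $C$ be the splice of nontrivial knots $\alpha\subset A$ and $\beta\subset B$ in arbitrary homology spheres. Then
\[\dim\Is(C)\geq4k_\alpha k_\beta+1.\]
If $A$ and $B$ are instanton $L$-spaces, then
\[\dim\Is(C)\geq8k_\alpha k_\beta-1,\]
and this is attained for every pair of positive integers $(k_\alpha,k_\beta)$.
\end{theorem}

Theorem \ref{thm:main} implies a second conjecture of Baldwin and Sivek \cite[Conjecture 1.5]{bs-splice}, along with the classification that they observed would follow from it.

\begin{corollary}\label{cor:su2}
If $Y$ is a toroidal rational homology sphere with $|H_1(Y)|\leq4$, then there is an irreducible representation $\pi_1(Y)\to SU(2)$.
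\end{corollary}

\begin{corollary}\label{cor:sl2}
A rational homology sphere with $|H_1|\leq4$ admits an irreducible $SL(2,\C)$-representation if and only if it is not $S^3$, a lens space, or $\mathbb{RP}^3\#\mathbb{RP}^3$.
\end{corollary}

For homology spheres these corollaries are due to Lidman, Pinz\'on-Caicedo, and Zentner \cite{lpz} and to Zentner \cite{zentner}, respectively. Ghosh, Sivek, and Zentner \cite{gsz} treated $SL(2,\C)$-representations when $H_1$ is 2-torsion or 3-torsion, so the new case of Corollary \ref{cor:sl2} is $H_1\cong\Z/4$. They leave the $SU(2)$ statement open for 2-torsion homology.

The Heegaard Floer analogue of Theorem \ref{thm:main} was proved by Hanselman, Rasmussen, and Watson \cite{hrw}, following work of Hedden--Levine \cite{hl} and Eftekhary \cite{eftekhary}. They reinterpret bordered Floer homology as a collection of immersed curves in a punctured torus. No bordered theory is available for instantons (see \cite{ly-torsion}), but we show that the curves exist nonetheless.

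To state this, fix a point $p$ in a torus $T$. A \emph{multicurve} is a finite sum $L=\sum m(w)\,w$ of primitive, unoriented free homotopy classes of loops in $T-p$, with $m(w)\geq0$. We write $i(\cdot,\cdot)$ for geometric intersection number, extended bilinearly. For a slope $s$, let $a_s$ be the simple arc of slope $s$ with both ends at $p$, and let $\gamma_s$ be a pair of sutures of slope $s$.

\begin{theorem}\label{thm:pairing}
To each compact, connected, oriented 3-manifold $M$ with torus boundary one can associate a multicurve $L(M)$ such that $\dim\SHI(M,\gamma_s)=i(L(M),a_s)$ for every slope $s$. If $Y=M_1\cup_TM_2$ and $L(M_j)=\sum m_j(w)\,w$, then
\[\dim\Is(Y)=i(L(M_1),L(M_2))+2\eta\]
for some integer $\eta$ with $0\leq\eta\leq\sum_wm_1(w)m_2(w)$.
\end{theorem}

In particular, $\dim\Is(Y)$ equals the intersection number when the multicurves share no component. We do not determine $\eta$ in general, and we do not claim that $L(M)$ agrees with the curve of \cite{hrw}.

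The form of Theorem \ref{thm:pairing} comes from \cite{hrw}, as does the idea of pulling curves tight and counting intersections near their corners. The proof of the pairing formula is different from theirs, and uses no chain-level constructions. Its key input is a theorem of Li and Ye \cite{ly1} expressing a surgery map as a sum of two bypass maps. Li and Ye also pictured bypass maps as angles between arcs, and used the octahedral diagram that appears in Lemma \ref{lem:flip} \cite{ly-dehn}.

We collect background in \S\ref{sec:background} and construct $L(M)$ in \S\ref{sec:curve}. Theorems \ref{thm:main} and \ref{thm:splice} and the corollaries are proved in \S\ref{sec:proofs}. The proof of the pairing formula is deferred to \S\ref{sec:pairing}; it depends only on \S\ref{sec:background} and on \S\ref{sec:curve} through Lemma \ref{lem:sym}.

\section{Background}\label{sec:background}

We work over $\C$. For a balanced sutured manifold we abbreviate
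\[H(M,\gamma)=\SHI(-M,-\gamma),\]
which has the same dimension as $\SHI(M,\gamma)$ \cite{km}. These groups, and maps between them, are natural up to nonzero scalars \cite{bs-nat}. We write $\doteq$ for equality up to such a scalar.

Let $M(1)$ denote $M$ with a ball removed and one suture on the new sphere. Then $\dim H(Y(1))=\dim\Is(Y)$ for closed $Y$, and $\dim H(M(1))=2\dim H(M)$ for sutured $M$. Connected sum with a closed manifold $Z$ multiplies dimensions by $\dim\Is(Z)$; see \cite[\S4]{bs-splice}. For a rational homology sphere, $\Is(Y)$ has Euler characteristic $|H_1(Y)|$ \cite{scaduto}.

Suppose $M\subset M'$, and $\xi$ is a contact structure on $M'-\operatorname{int}M$ with convex boundary divided by $\gamma\cup\gamma'$. There is then a \emph{gluing map} $H(M,\gamma)\to H(M',\gamma')$. Up to $\doteq$, it depends only on the isotopy class of $\xi$ and respects composition \cite{bs-contact,li-gluing}. Contact 1-handles induce isomorphisms. The excision isomorphism $H(M_1\sqcup M_2)\cong H(M_1)\otimes H(M_2)$ commutes with gluing maps on either factor. The three gluing maps of a bypass triangle form an exact triangle \cite{bs-trefoil}.

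Taut sutured manifolds have $H\neq0$, while the adjunction inequality gives $H=0$ if $R_+(\gamma)$ is compressible \cite{km}. We will encounter unions $Q_1\sqcup Q_2$ which satisfy $\chi(R_+)=\chi(R_-)$ although neither component does, and for these we set $H=0$. A 1-handle joining $Q_1$ to $Q_2$ then still induces an isomorphism. Indeed, in a closure of the resulting manifold, replacing $R_+(Q_j)$ by $R_-(Q_j)$ for a suitable $j$ lowers the genus of the distinguished surface without changing its homology class. The group therefore vanishes by adjunction.

\begin{theorem}[{\cite[\S4]{ly1}}]\label{thm:ly}
Let $\alpha\subset\partial M$ be a simple closed curve meeting $\gamma$ twice. Let $\psi_\pm$ be the two bypass attachments near $\alpha$ which change $\gamma$ by a Dehn twist along $\alpha$, with result $\gamma'$. Let $(M_0,\gamma_0)$ be the result of attaching a contact 2-handle along $\alpha$. There is an exact triangle
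\[\cdots\to H(M,\gamma)\xrightarrow{\rho}H(M,\gamma')\to H(M_0,\gamma_0)\to\cdots\]
in which $\rho=c_+\psi_++c_-\psi_-$ for some nonzero scalars $c_\pm$.
\end{theorem}

This is the surgery triangle for a pushoff of $\alpha$. Its maps are induced by 2-handle cobordisms between closures, so the maps associated to disjoint curves commute up to $\doteq$.

By a \emph{knot manifold} we mean an irreducible rational homology solid torus $M$ with incompressible boundary. Let $\lambda$ be its rational longitude, of order $n$ in $H_1(M)$. Fix a slope $\mu$ at distance one from $\lambda$. The Dehn fillings with $s\neq\lambda$ satisfy
\begin{equation}\label{eq:order}
|H_1(M(s))|=n\cdot|\operatorname{Tors}H_1(M)|\cdot|s\cdot\lambda|\geq n^2|s\cdot\lambda|.
\end{equation}
Choose a connected, incompressible, norm-minimizing surface $S$ generating $H_2(M,\partial M)$, bounded by $n$ coherently oriented copies of $\lambda$. Then $\chi(S)\leq0$, with equality only if $S$ is an annulus and $n=2$. Cutting along $S$ gives a taut sutured manifold $M_S$ with sutures $\partial S$. We set
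\[k(M)=\dim H(M_S)\geq1.\]
For the exterior of a knot $\alpha$ in a homology sphere, this is $k_\alpha$.

The surface $S$ induces a $\frac12\Z$-valued grading on each $H(M,\gamma_s)$, supported in
\[|j|\leq\tfrac12\big(n|s\cdot\lambda|-\chi(S)\big).\]
The summand at the upper limit is the homology of the sutured manifold obtained by decomposing along $S$. In a bypass triangle of three slopes, each map has degree $\pm\frac n2|s\cdot\lambda|$, where $s$ is the slope not involved in that map. The three degrees sum to zero, and the two bypass triangles on the same slopes have opposite degrees. For these facts see \cite[Theorem 2.21]{ly-diagrams} and \cite[Lemmas 2.5 and 2.6]{ly1}.

\begin{lemma}\label{lem:top}
The group $H(M,\gamma_\mu)$ has dimension $k(M)$ in grading $(n-\chi(S))/2$. The group $H(M,\gamma_\lambda)$ has dimension $2k(M)$ in grading $-\chi(S)/2$.
\end{lemma}

\begin{proof}
Decomposing along $S$ gives $M_S$ in the first case. In the second it gives $M_S$ with one suture $c$ replaced by three parallel copies.

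We use the invariance of $H$ under horizontal decompositions, and under decompositions along product annuli whose boundary curves are homologically essential in $R_\pm$ \cite[Propositions 6.6, 6.7, and \S7]{km}. A horizontal decomposition splits the second manifold into $M_S$, a product, and a copy of $S\times I$ with $c$ tripled. If $\partial S$ is connected, then $S$ has positive genus, and we cut this last piece along a nonseparating product annulus. In either case a curve parallel to $c$ is now homologically essential. The product annulus over it splits off a solid torus with four longitudinal sutures, leaving a product. This solid torus has $\dim H=2$ \cite[\S3]{km-alex}.
\end{proof}

We also need the following form of conjugation symmetry; compare \cite[Lemma 2.5]{bs-trefoil}.

\begin{lemma}\label{lem:conj}
There are isomorphisms $H(M,\gamma)\to H(M,-\gamma)$ which reverse the gradings induced by surfaces. Up to $\doteq$, they intertwine the gluing map of $\xi$ with that of $\xi$ with its coorientation reversed.
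\end{lemma}

\begin{proof}
If $(Z,R)$ is a closure for $\gamma$, then $(Z,-R)$ is a closure for $-\gamma$. Multiply the degree $d$ part of the relatively $\Z/8$-graded instanton homology of $Z$ by $(\sqrt{-1})^d$. This anticommutes with the operator $\mu(\Sigma)$ of every surface and commutes with $\mu(\mathrm{pt})$, so it gives a grading-reversing isomorphism as claimed. It commutes up to a scalar with every cobordism map, since those are homogeneous. Finally, the contact handle maps and the isomorphisms relating different closures are built from cobordisms which do not depend on the orientation of $R$.
\end{proof}

\section{The curve of a manifold with torus boundary}\label{sec:curve}

Let $M$ have a torus boundary component $T=\R^2/\Z^2$, and let $p$ be the image of the lattice. We allow one further boundary torus carrying a fixed pair of parallel essential sutures. This generality is needed only in Lemma \ref{lem:wrap}, and we prove Theorem \ref{thm:pairing} in it, with $\Is(Y)$ replaced by $H(Y(1))$. Write $V(s)=H(M,\gamma_s)$. A \emph{line} is a straight closed curve $\ell_s\subset T-p$ of slope $s$.

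Orient $T$ so that contact structures on a collar twist counterclockwise. For lattice vectors with $\det(v,v')=1$, there is a basic slice from $\gamma_v$ to $\gamma_{v'}$ with relative Euler class dual to $v'-v$. It is unique up to isotopy rel boundary \cite{honda}. Its gluing map
\[\psi(v,v'):V(v)\to V(v')\]
therefore does not depend on the isotopies used to position the sutures. The map $\psi(-v,-v')$ is the bypass map of the opposite sign.

We attach $\psi(v,v')$ to the corner between $v$ and $v'$ at $p$. The three corners of a lattice triangle of area $\frac12$ then give a bypass exact triangle. The classification in \cite{honda} also gives
\begin{align}
\psi(v+v',v')\,\psi(v,v+v')&\doteq\psi(v,v'),\label{eq:compose}\\
\psi(v,v+v')\,\psi(v'-v,-v)&\doteq\psi(-v,-v-v')\,\psi(v-v',v);\label{eq:shuffle}
\end{align}
see also \cite[Lemmas 2.11 and 2.12]{ly1}.

Triangulate $T$ with one vertex $p$ and three edges $a,b,c$. We obtain three vector spaces $V(a),V(b),V(c)$ and six maps, forming one exact triangle for each face. This is a finite-dimensional module over a string algebra, so it is a direct sum of string and band modules \cite{cb}. Exactness would fail at the end of a string, so only bands occur.

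Concretely, there is a multicurve $L=\sum m(w)\,w$, drawn without backtracking across the edges, and a local system of rank $m(w)$ on each $w$, with the following properties. The space $V(e)$ is the sum of the fibers over the points of $L\cap e$. The map at a corner is parallel transport along the arcs which cut off that corner, and is zero on the other fibers. We define $L(M)=L$.

\begin{lemma}\label{lem:flip}
The multicurve $L(M)$ is unchanged by rescaling the six maps, and is independent of the triangulation. In particular, $\dim V(s)=i(L(M),a_s)$ for all $s$.
\end{lemma}

\begin{proof}
Passing through a face from one side to another defines a linear relation, namely the graph of a corner map or its inverse. Composing these along $w$ gives a relation $C$ on some $V(e)$. Let $C^\sharp$ consist of the vectors $x_0$ which extend to a sequence $(x_j)_{j\in\Z}$ with consecutive terms related by $C$. Let $C^\flat$ be spanned by those for which the sequence can be chosen to vanish for $j\gg0$ or for $j\ll0$. Checking on band modules gives the usual formula
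\[m(w)=\dim C^\sharp/C^\flat\]
(see \cite{cb}), and this number is insensitive to rescaling.

Any two triangulations are related by flips. So consider a parallelogram with vertices $1,2,3,4$ in counterclockwise order, and write $V_{ij}$ for the group of the segment $ij$. It suffices to show that the relation for passing between two sides is the same, up to a scalar, for the two diagonals. For adjacent sides this is \eqref{eq:compose}.

For the opposite sides $12$ and $34$, the diagonal $13$ relates $x\in V_{12}$ and $y\in V_{34}$ when they have the same image in $V_{13}$. The diagonal $24$ relates them when they are the images of a single $z\in V_{24}$. By \eqref{eq:shuffle} we may rescale so that the second condition implies the first.

Conversely, suppose $x$ and $y$ have the same image in $V_{13}$. The composite $V_{34}\to V_{13}\to V_{14}$ is zero, so $x$ maps to zero in $V_{14}$ by \eqref{eq:compose}. Hence $x$ is the image of some $z\in V_{24}$. Subtracting the images of $z$, we may assume that $x=0$. Then $y$ comes from $V_{14}$ by exactness. The map $V_{14}\to V_{34}$ factors through $V_{24}$ by \eqref{eq:compose}, and $V_{14}\to V_{24}\to V_{12}$ is zero. This produces the required $z$. The other pair of opposite sides is handled in the same way.
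\end{proof}

For example, a solid torus with meridian $r$ has $\dim V(r)=0$, and $\dim V(s)=1$ when $|r\cdot s|=1$. Its multicurve is therefore the line $\ell_r$.

When $M$ is a knot manifold, take $\lambda=(1,0)$ and $\mu=(0,1)$ to be edges of the triangulation. The six maps are homogeneous, and the classification of modules applies equally to the graded module. By the degrees recalled in \S\ref{sec:background}, a lift of each component to the plane has a \emph{height function} $\pm ny+\text{constant}$. Here the grading of each crossing with an edge is the height of the midpoint of that edge. In particular,
\begin{equation}\label{eq:class}
[w]\in\Z\lambda\subset H_1(T)\quad\text{for every component $w$ of $L(M)$.}
\end{equation}
We orient $S$ so that height increases with $y$.

\begin{lemma}\label{lem:sym}
The multicurve $L(M)$ is invariant under the involution $-1$ of $T$. For a knot manifold, this symmetry negates heights.
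\end{lemma}

\begin{proof}
Identify $-\gamma_s$ with $\gamma_s$ by an isotopy. Reversing the coorientation of a basic slice negates its Euler class. So Lemma \ref{lem:conj} gives grading-reversing automorphisms of the $V(s)$ which intertwine $\psi(v,v')$ and $\psi(-v,-v')$ up to scalars.
\end{proof}

We now pull the curves tight, as in \cite{hrw}. Let $X$ be the metric completion of the universal cover of the flat surface $T-p$. This is a CAT(0) space. The added points, called \emph{pegs}, have infinite cone angle, so directions at a peg are indexed by $\R$. Each lift of a nonperipheral loop has an axis in $X$.

A nonperipheral component of $L$ is thus either a line or has a unique taut representative, which we call a \emph{polygon}. A polygon consists of primitive lattice segments, its \emph{edges}, joined at pegs. At each such peg the curve sweeps through an interval $J\subset\R$ of directions, of length at least $\pi$, whose endpoints are the directions of the two edges. We call $J$ a \emph{turn}; it is defined up to translation by $2\pi$.

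We include an endpoint in $J$ exactly when the curve crosses the corresponding edge, that is, passes its two ends on opposite sides. With this convention, the curve crosses a primitive segment leaving the peg if and only if the direction of the segment lies in $J$. A component of multiplicity $m$ is regarded as $m$ separate copies. Note that
\begin{equation}\label{eq:lines}
i(L,\ell_s)=\sum_\sigma|\sigma\cdot s|,
\end{equation}
where $\sigma$ runs over the edges and lines of $L$.

\begin{lemma}\label{lem:wrap}
The multicurve $L=L(M)$ has no peripheral component, and each of its turns has length at most $2\pi$.
\end{lemma}

\begin{proof}
Let $K_s$ be the multicurve of $T\times I$, with sutures $\gamma_s$ on the other boundary component. Gluing this manifold to $M$ gives $(M,\gamma_s)$. Since removing a ball doubles the dimension, Theorem \ref{thm:pairing} says that
\begin{equation}\label{eq:double}
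2\,i(L,a_s)=i(L,K_s)+2\eta.
\end{equation}

First take $M$ to be a solid torus, and let $|r\cdot s|=1$. We find that $i(\ell_s,K_s)=0$. Hence $\ell_r$ is not a component of $K_s$, and so $i(\ell_r,K_s)=2$. Regard a line for the moment as a polygon with one edge and a turn of length $\pi$. By \eqref{eq:lines}, the nonperipheral part of $K_s$ has exactly two edges, both of slope $s$. Let its turns have lengths $j_1\pi$ and $j_2\pi$, and let $q$ be the multiplicity of the peripheral loop in $K_s$. Then
\[j_1+j_2+2q=i(K_s,a_r)=\dim\KHI(\text{Hopf link})\leq4,\]
the last bound coming from the skein triangle of \cite{km-alex}. Thus $q\leq1$, and some turn of $K_s$ has length at most $2\pi$.

Now let $M$ be arbitrary, and let $q'$ be the peripheral multiplicity of $L$. For all but finitely many $s$, every nonperipheral component of $L$ crosses $\ell_s$ and so is not a component of $K_s$. For such $s$ we have $\eta\leq qq'\leq q'$. Draw $K_s$ as two parallel copies of $a_s$, joined inside a disk around $p$ which the nonperipheral part of $L$ avoids. This shows that
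\[i(L,K_s)\leq2\big(i(L,a_s)-2q'\big).\]
By \eqref{eq:double} we get $4q'\leq2q'$. So $q'=\eta=0$, and this drawing realizes the intersection number.

Suppose $L$ has a turn longer than $2\pi$. Choose $s$ as above with a direction $\theta$ such that $[\theta,\theta+2\pi]$ lies in the interior of that turn. By Lemma \ref{lem:sym}, $K_s$ has a turn starting at $\theta$ of length at most $2\pi$. The two turns bound a bigon in our drawing, a contradiction.
\end{proof}

Let $M$ be a knot manifold. By \eqref{eq:class}, all lines in $L(M)$ have slope $\lambda$. Theorem \ref{thm:pairing} and \eqref{eq:order} therefore give
\begin{equation}\label{eq:fill}
i(L(M),\ell_s)=\dim\Is(M(s))\geq n^2|s\cdot\lambda|>0\qquad(s\neq\lambda).
\end{equation}
We call the pegs at height $-\chi(S)/2$ the \emph{top row}, and those at height $\chi(S)/2$ the \emph{bottom row}. A \emph{top cap} is a turn in the top row containing $[0,\pi]$. The image of a top cap under the symmetry of Lemma \ref{lem:sym} is a \emph{bottom cap}.

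\begin{lemma}\label{lem:caps}
There are exactly $k(M)$ top caps. If $\chi(S)<0$, then no turn is both a top and a bottom cap. If $\chi(S)=0$, then all edges of $L(M)$ are horizontal.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:top}, the multicurve crosses the horizontal segments of the top row $2k(M)$ times, and it crosses no higher horizontal segment. It thus makes $k(M)$ excursions above the top row, each passing over at least one peg. It crosses the vertical segments just above that row only $k(M)$ times. So each excursion passes over exactly one peg, crossing both horizontal segments there, and belongs to a top cap. A turn containing two such excursions would have length at least $3\pi$, which Lemma \ref{lem:wrap} forbids.

If $\chi(S)<0$, then the top and bottom rows are different. If $\chi(S)=0$, then each lifted component crosses horizontal segments in only one row. It can therefore be made disjoint from $\ell_\lambda$, and we apply \eqref{eq:lines}.
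\end{proof}

\section{The proofs}\label{sec:proofs}

Let $Y=M_1\cup_TM_2$ be a rational homology sphere, where the $M_j$ are knot manifolds. Write $L_j,\lambda_j,S_j,k_j$ for the associated data, and note that $\lambda_1\neq\lambda_2$. Theorem \ref{thm:pairing} gives
\[\dim\Is(Y)\geq i(L_1,L_2).\]
The right side counts \emph{crossings}: pairs of lifts to the hyperbolic plane whose endpoints are linked at infinity, modulo deck transformations.

Two turns at the same peg are \emph{linked} if they intersect and neither contains the other. They \emph{interlace} if moreover their four endpoints are distinct. Two axes in $X$ meet in a connected set, so axes whose turns interlace at a peg meet nowhere else.

\begin{lemma}\label{lem:cross}
Consider a lift of a component of $L_1$ and a lift of a component of $L_2$.
\begin{enumerate}
\item They cross if their axes meet transversely away from the pegs, or if their turns are linked at some peg. They do not cross if their axes are disjoint, or meet only at one peg where the turns are not linked.
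\item Suppose their turns are linked at two different pegs. Then these pegs are the ends of a common edge, and at each of them the two turns intersect only in the direction of that edge.
\end{enumerate}
\end{lemma}

\begin{proof}
For linked turns, place the peg at $\infty$ in the upper half-plane. The primitive segments leaving it become vertical lines, and the two lifts become semicircles. Some vertical line meets both semicircles, and each semicircle meets a vertical line that the other misses. So the semicircles cross. In the remaining cases of (1), the curves can be drawn near their axes so as to meet once or not at all.

For (2), the axes share the segment between the two pegs $P$ and $P'$. Let $e=PP_1$ be its first edge. Suppose the turns at $P$ lie on the same side of $e$. As neither contains the other, exactly one contains the direction of $e$. The curves then pass $P_1$ on opposite sides, their turns at $P_1$ are disjoint, and their axes separate there. This is impossible.

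So the turns at $P$ lie on opposite sides of $e$, and both contain its direction. The same is then true at $P_1$, where the axes separate. Hence $P'=P_1$.
\end{proof}

By Lemma \ref{lem:sym}, if $J$ is a turn of $L_j$ then so is $J+\pi$. Given turns $J$ of $L_1$ and $J'$ of $L_2$, each integer $m$ for which $J$ and $J'+m\pi$ are linked thus gives two linked pairs of turns, exchanged by the symmetry.

\begin{lemma}\label{lem:translate}
Let $J$ and $J'$ be turns.
\begin{enumerate}
\item Suppose each contains a closed interval of length $\pi$. Then $J$ is linked with two translates $J'+m\pi$, one on each side of $J$. These translates can be chosen so that, if an overlap is a single point, then one of the two turns is a closed interval of length $\pi$ ending at that point.
\item Some translate $J'+m\pi$ interlaces $J$, unless the shorter turn has length $\pi$ and all four endpoints are congruent mod $\pi$.
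\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $m$ minimal such that $J''=J'+m\pi$ extends strictly further right than $J$, and $J$ extends strictly further left than $J''$. By minimality, either $J''-\pi$ extends at least as far left as $J$, or $J$ extends at least as far right as $J''-\pi$. Accordingly, $J\cap J''$ contains $J\cap(J+\pi)$ or $(J''-\pi)\cap J''$. Both sets are nonempty, and each is a point only in the stated case. The other side is symmetric.

For (2), outside the exceptional case some translate of the shorter turn contains an endpoint of the longer one in its interior. These two interlace.
\end{proof}

\begin{proposition}\label{prop:four}
If $\chi(S_1)<0$ and $\chi(S_2)<0$, then $i(L_1,L_2)\geq4k_1k_2$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:translate}(1) to each pair of top caps. Together with the symmetry, this gives $4k_1k_2$ distinct linked pairs of caps.

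Suppose two of them determine the same crossing. By Lemma \ref{lem:cross}(2), they occur at the ends of a common edge $e$, with one-point overlaps. At each end, one of the caps is then a closed interval of length $\pi$. If that cap belongs to $L_j$, its endpoints are the directions of $\lambda_j$, so $e$ has slope $\lambda_j$. Since $\lambda_1\neq\lambda_2$, the index $j$ is the same at both ends.

Thus $L_j$ has caps of length $\pi$ at both ends of $e$, which lie in the same row. It crosses $e$, so it passes over one end and under the other. One of these is therefore a top cap and the other a bottom cap, contradicting $\chi(S_j)<0$.
\end{proof}

The next two propositions supply a fifth crossing.

\begin{proposition}\label{prop:five}
If $\chi(S_1)<0$ and $\chi(S_2)<0$, then $i(L_1,L_2)\geq5$.
\end{proposition}

\begin{proof}
Suppose not. Then $k_1=k_2=1$, and the four crossings just found are the only ones. In particular, no edge or line of $L_1$ meets an edge or line of $L_2$ transversely away from the pegs. By \eqref{eq:fill}, neither multicurve contains a line. Moreover,
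\begin{equation}\label{eq:det}
|\sigma_1\cdot\sigma_2|\leq1\quad\text{for all edges $\sigma_j$ of $L_j$.}
\end{equation}
By Lemma \ref{lem:wrap}, every polygon has at least two turns, since one with a single turn would be a line.

We claim that every turn is a cap. Suppose a turn $J$ of $L_1$ is not. Then $J$ interlaces no turn of $L_2$. By Lemma \ref{lem:translate}(2), all edges of $L_2$ are parallel to those of $J$, and by \eqref{eq:fill} their slope is $\lambda_2$. The component of $L_2$ containing the top cap then lies in the top row, so it has a turn which is not a cap. The same argument now shows that all edges of $L_1$ have slope $\lambda_2$. This contradicts \eqref{eq:fill}, and the claim follows by symmetry.

So $L_1$ is a single polygon with two edges $u,u'$, each joining the bottom row to the top row. They are not parallel, by \eqref{eq:fill}. Hence the turns have length strictly between $\pi$ and $2\pi$, and $[L_1]$ is a nonzero multiple of $\lambda_1$. The same holds for $L_2$, with edges $v,v'$.

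Suppose $L_1$ and $L_2$ have an edge in common, and take lifts through the same lift of that edge. They are distinct, because $\lambda_1\neq\lambda_2$. By Lemma \ref{lem:sym}, the half-turn about the midpoint of the edge preserves and reverses both lifts. So they cross. Each of our four crossings is linked at a unique peg, by Lemmas \ref{lem:cross}(2) and \ref{lem:translate}(1), whereas this half-turn fixes no peg. We have found a fifth crossing.

Otherwise the four slopes are distinct. By \eqref{eq:det} we may choose coordinates and signs so that
\[u=(1,0),\quad v=(0,1),\quad u'=(1,y),\quad v'=(x,1),\]
with $xy\neq0$. Then $|1-xy|=1$ gives $xy=2$, so the slopes of $u,u'$ alternate with those of $v,v'$ in $\mathbb{RP}^1$. Take a turn from each curve. The endpoints of the shorter turn divide $\mathbb{RP}^1$ into two arcs, which that turn covers once and twice respectively. The longer turn has an endpoint in each arc. It therefore interlaces three translates of the shorter one, and we get six crossings, a contradiction.
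\end{proof}

\begin{proposition}\label{prop:annulus}
If $\chi(S_1)=0$, then $i(L_1,L_2)\geq5$.
\end{proposition}

\begin{proof}
Take $\lambda_1$ to be horizontal. By Lemma \ref{lem:caps}, all edges and lines of $L_1$ are horizontal. Their number $N$ is at least four, by \eqref{eq:lines} and \eqref{eq:fill} with $n=2$. If $L_2$ contains a line, then that line gives at least $N$ crossings. A pair of caps gives one more, by Lemma \ref{lem:translate}(1).

Otherwise $L_2$ has a non-horizontal edge, by \eqref{eq:fill}. Let $J'$ be an adjacent turn, and say that the edge is at its left endpoint $\theta$. Every line of $L_1$ crosses this edge. Every turn of $L_1$ has a translate whose right endpoint is the first horizontal direction after $\theta$, and this translate interlaces $J'$. We obtain $N$ crossings, in each of which the axes meet at a single point.

Finally, a cap of $L_1$ has a translate linked with $J'$ on the right. If the right endpoint of $J'$ is not horizontal, this follows as before. If it is horizontal, then $J'$ is longer than $\pi$, and Lemma \ref{lem:translate}(1) applies. This is a new crossing.
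\end{proof}

For the examples below, let $E_k$ be the exterior of the genus one twist knot with Alexander polynomial $kt-(2k-1)+kt^{-1}$. Thus $E_1$ is a trefoil exterior. Up to mirroring, its fillings satisfy
\[\dim\Is(E_k(a/b))=|a-b|+(2k-1)|b|\qquad(a\neq0)\]
by \cite{bs-conc}. By \eqref{eq:lines} and \eqref{eq:fill}, $L(E_k)$ has no lines, $2k-1$ edges of slope $\mu$, and one edge of slope $\mu\pm\lambda$. It therefore has $2k$ turns. The Alexander polynomial gives $k(E_k)\geq k$, so equality holds and every turn is a cap.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Some prime summand of $Y$ is toroidal, and $\dim\Is$ is multiplicative and positive on rational homology spheres. So we may assume that $Y$ is irreducible. An incompressible torus then splits $Y$ into two knot manifolds, and Propositions \ref{prop:five} and \ref{prop:annulus} give the bound.

For sharpness, glue two trefoil exteriors so that $L_1$ has edges $(1,0),(0,1)$ with $\lambda_1=(1,-1)$, while $L_2$ has edges $(2,1),(1,1)$ with $\lambda_2=(1,0)$ or $(3,2)$. Each of these triples of slopes is a Farey triangle, so such gluings exist. The resulting manifolds have $|H_1|=1$ and $5$, respectively.

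The two curves share no edge, so $\eta=0$ and Lemma \ref{lem:cross}(1) accounts for all crossings. The edges $(0,1)$ and $(2,1)$ meet once away from the pegs, and no other pair of edges does. In both cases, each endpoint of the longer turn lies in exactly one translate of the shorter, giving four crossings at the pegs. Hence $\dim\Is=5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splice}]
A closed summand $Z$ of either knot exterior multiplies both $\dim\Is(C)$ and $k_\alpha k_\beta$ by $\dim\Is(Z)$. This factor is at least one, and equals one in the $L$-space case. We may thus assume that both exteriors are knot manifolds. Their Seifert surfaces have $\chi<0$, and $\dim\Is(C)$ is odd. The first bound now follows from Proposition \ref{prop:four}.

Suppose $A$ and $B$ are instanton $L$-spaces, and take $\lambda_1=(1,0)$ and $\lambda_2=(0,1)$. Then $i(L_1,\ell_{\lambda_2})=\dim\Is(A)=1$. So $L_1$ has exactly one non-vertical edge or line, and it has horizontal extent one. If it is an edge, then its ends have opposite heights by Lemma \ref{lem:sym}. It therefore meets at most one top cap, which we call \emph{exceptional}, and in that case it makes an angle of at most $\pi/4$ with the vertical.

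By Lemma \ref{lem:wrap}, the endpoints of a top cap $J$ of $L_1$ thus satisfy
\[a\in[-\tfrac\pi2,-\tfrac\pi4],\qquad b\in[\tfrac{5\pi}4,\tfrac{3\pi}2].\]
Both are vertical unless $J$ is exceptional, in which case one of them is. Likewise, after translating by a multiple of $\pi$, a top cap $J'$ of $L_2$ has endpoints
\[a'\in[0,\tfrac\pi4],\qquad b'\in[\tfrac{7\pi}4,2\pi],\]
with the analogous property.

The translates $J'-\pi$ and $J'$ interlace $J$. So does $J'+\pi$, unless $(b,a')=(\frac{5\pi}4,\frac\pi4)$, and so does $J'-2\pi$, unless $(a,b')=(-\frac\pi4,\frac{7\pi}4)$. These failures require both caps to be exceptional, and at most one of them can occur. Hence
\[i(L_1,L_2)\geq2(4k_\alpha k_\beta-1),\]
and the second bound follows by parity.

Finally, splice $E_k$ to $E_{k'}$, choosing the mirror for which the two diagonal edges coincide. The multicurves have no common component, and no edges meet transversely away from the pegs. One of the two failures above does occur, so there are exactly $8kk'-2$ interlacing pairs. The common edge contributes at most one further crossing. The dimension is thus $8kk'-1$. (Splices with twist knots are also computed in \cite{ly2}.)
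\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:su2}]
By Theorem \ref{thm:main}, $Y$ is not an instanton $L$-space. A rational homology sphere with $|H_1|\leq4$ which is not an instanton $L$-space has an irreducible $SU(2)$-representation, by \cite[Corollary 4.10]{bs-stein}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sl2}]
The listed manifolds have only abelian representations in $SL(2,\C)$. Conversely, suppose $Y$ has no irreducible representation. Then neither does any prime summand. A summand cannot be hyperbolic, since the holonomy would lift to $SL(2,\C)$, and it cannot be toroidal, by Corollary \ref{cor:su2}. By geometrization it is Seifert fibered.

By \cite{sz}, a prime Seifert fibered rational homology sphere with no irreducible $SU(2)$-representation is $S^3$, is a lens space, or has base orbifold $S^2(2,4,4)$ or $S^2(3,3,3)$. In the last two cases $|H_1|\geq8$. So $Y$ is $S^3$ or a sum of lens spaces, and the only nontrivial such sum with $|H_1|\leq4$ is $\mathbb{RP}^3\#\mathbb{RP}^3$.
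\end{proof}

\section{The framed instanton homology of a union along a torus}\label{sec:pairing}

It remains to prove the formula for $\dim\Is(Y)$ in Theorem \ref{thm:pairing}. We will drill out the edges of a triangulation of $T$, which leaves $M_1$ and $M_2$ joined along two disks. We therefore begin by studying gluing along a disk.

Let $N$ be obtained from $Q$ by attaching $D\times I$ along disks $D',D''\subset\partial Q$. Fix sutures on the rest of $\partial Q$, with $2m$ endpoints on each of $\partial D'$ and $\partial D''$. Identify these two sets of points using the product structure, and label them cyclically by $\Z/2m$. Chord diagrams $\delta\subset D'$ and $\delta'\subset D''$ complete the sutures on $Q$, giving $Q(\delta,\delta')$. A system of arcs $\tau\subset\partial D\times I$ completes them on $N$, giving $N(\tau)$. We think of $D'$ as the bottom and $D''$ as the top, and write $\tau_0$ for the system of vertical arcs.

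Let $r$ denote the rotation $x\mapsto x+1$. After rounding corners, a contact structure on $D\times I$ which glues $Q(\delta,\delta')$ to $N(\tau)$ has dividing set
\[r^{-1}\delta\;\cup\;\tau\;\cup\;r\delta'.\]
We choose the direction of the labeling so that the shifts are as shown. Call the triple $(\delta,\tau,\delta')$ \emph{connected} if this curve is connected. The ball then carries a unique tight contact structure with this boundary, which defines a map
\[G(\delta,\tau,\delta'):H(Q(\delta,\delta'))\to H(N(\tau)).\]
These maps have the following properties.
\begin{enumerate}
\item[(G1)] If two connected triples differ by a bypass in one entry, then their maps $G$ commute with the bypass map, up to $\doteq$. Indeed, one ball is obtained by attaching a bypass to the other. A bypass on a sphere which keeps the dividing set connected is trivial, so the union is again tight \cite{honda-gluing}.
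\item[(G2)] The $I$-invariant contact structures on $D\times I$ give the maps $G(\delta,\tau_0,r^{-1}\delta)$. We call these the \emph{invariant gluing maps}.
\item[(G3)] Suppose $\tau$ has exactly two \emph{through-strands}, meaning arcs from bottom to top. Let $\delta$ and $\delta'$ consist of the other arcs of $\tau$ at the bottom and top, together with a chord joining the ends of the through-strands. Then $G(\delta,\tau,\delta')$ is a contact 1-handle map, and hence an isomorphism.
\end{enumerate}

\begin{lemma}\label{lem:square}
Suppose $\tau$ has exactly four through-strands. For each of the two planar pairings of these strands, form $\delta$ from the bottom arcs of $\tau$ and that pairing, and form $\delta'$ from the top arcs and the other pairing. The sum of the two resulting maps $G(\delta,\tau,\delta')$ is an isomorphism onto $H(N(\tau))$.
\end{lemma}

\begin{proof}
An outermost bottom arc of $\tau$ forms a zigzag with the corresponding chord of $r^{-1}\delta$, so it can be deleted when counting components. The same holds at the top. We are left with the union of the two different pairings of four points, so both triples are connected.

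Apply the bypass triangle along an arc crossing three through-strands. The other two terms each have two through-strands, and (G3) identifies them with the two groups $H(Q(\delta,\delta'))$. By (G1), one of our two maps is the map of the triangle into $H(N(\tau))$. The other is a right inverse, up to a scalar, of the map out of $H(N(\tau))$. So the triangle splits.
\end{proof}

For $m=3$ there are five chord diagrams:
\begin{gather*}
\beta_0=\{01,23,45\},\qquad\beta_1=\{12,34,50\},\\
\delta_0=\{03,12,45\},\qquad\delta_1=\{14,23,50\},\qquad\delta_2=\{25,34,01\}.
\end{gather*}
We have $r\delta_i=\delta_{i+1}$, with indices mod 3, and $(\delta_i,\tau_0,\delta_j)$ is connected exactly when $j\neq i+1$. Bypasses in $D'$ run $\delta_i\to\delta_{i+1}$. (Otherwise a bypass layer followed by an invariant layer would be a tight ball bounded by the disconnected triple $(\delta_i,\tau_0,\delta_{i+1})$.) Bypasses in $D''$, which has the opposite orientation, run $\delta_j\to\delta_{j-1}$.

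Given exact triangles $u:U_i\to U_{i+1}$ and $w:W_{i+1}\to W_i$ and nonzero scalars $t=(t_0,t_1,t_2)$, define
\[U\otimes_tW=\Big(\bigoplus_iU_i\otimes W_i\Big)\Big/\big\langle\, ux\otimes y-t_i\,x\otimes wy\ :\ x\in U_i,\ y\in W_{i+1}\big\rangle.\]

\begin{lemma}\label{lem:hexagon}
Suppose there are isomorphisms $H(Q(\delta_i,\delta_{j-1}))\cong U_i\otimes W_j$ under which the bypass maps in $D'$ and $D''$ are nonzero multiples of $u\otimes1$ and $1\otimes w$. Then for some $t$, the five invariant gluing maps induce an isomorphism
\[H(Q(\beta_0,\beta_1))\oplus H(Q(\beta_1,\beta_0))\oplus(U\otimes_tW)\longrightarrow H(N(\tau_0)).\]
\end{lemma}

\begin{proof}
Let $g_i$ be the invariant gluing map on $U_i\otimes W_i$. By (G1), both $g_{i+1}(u\otimes1)$ and $g_i(1\otimes w)$ are $\doteq G(\delta_i,\tau_0,\delta_i)$. So the map in the statement is well defined for some $t$.

Consider the bypass triangle along the strands $5,0,1$ of $\tau_0$. The annulus and $D'$ induce the same orientation on their common boundary, so it takes the form
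\[H(N(\tau_2))\xrightarrow{f}H(N(\tau_0))\xrightarrow{h}H(N(\tau_1))\xrightarrow{\partial}H(N(\tau_2)).\]
Here $\tau_1$ has bottom arc $50$, top arc $01$, and a strand from $1$ at the bottom to $5$ at the top. Similarly, $\tau_2$ has bottom arc $01$, top arc $50$, and a strand from $5$ at the bottom to $1$ at the top. The strands $2,3,4$ are vertical in both. Lemma \ref{lem:square} gives
\begin{align*}
H(N(\tau_1))&\cong H(Q(\beta_1,\beta_0))\oplus(U_1\otimes W_0),\\
H(N(\tau_2))&\cong H(Q(\beta_0,\beta_1))\oplus(U_2\otimes W_2).
\end{align*}
By (G1), $f$ restricts to the invariant gluing map on each summand. Likewise, $h$ composed with the invariant gluing map on $H(Q(\beta_1,\beta_0))$ is the inclusion of that summand, up to a scalar. In particular, $\partial$ vanishes on that summand.

Tracing the curves shows that the four triples
\[(\delta_1,\tau_2,\delta_2),\quad(\delta_2,\tau_2,\delta_2),\quad(\delta_0,\tau_1,\delta_2),\quad(\delta_1,\tau_1,\delta_0)\]
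are connected. By (G1), the first two give $\partial\doteq u\otimes w$ on $U_1\otimes W_0$. The last two give $hg_0\doteq u\otimes1$ and $hg_1\doteq1\otimes w$. Exactness of $U$ and $W$ implies that
\[\ker(u\otimes w)=\im(u\otimes1)+\im(1\otimes w),\]
so our map is surjective.

Let $x_i$ and $y_i$ be the ranks of $U_i\to U_{i+1}$ and $W_{i+1}\to W_i$. The map $u\otimes w:U_1\otimes W_0\to U_2\otimes W_2$ has rank $x_1y_2$, so
\[\dim\ker(u\otimes w)+\dim\coker(u\otimes w)=\sum_ix_i(y_i+y_{i-1}).\]
Splitting $U$ and $W$ into triangles with two one-dimensional terms shows that this is also $\dim U\otimes_tW$. Our map is therefore an isomorphism.
\end{proof}

Now let $Y=M_1\cup_TM_2$, and write $V_j(e)=H(M_j,\gamma_e)$. Let $\Theta=a\cup b\cup c$ be the 1-skeleton of a triangulation of $T$. Let $D_+$ and $D_-$ be the two disks complementary to a ribbon neighborhood of $\Theta$.

For $s=(s_a,s_b,s_c)\in\{0,1,\infty\}^3$, define a surface $\Sigma(s)\subset Y$ by modifying this ribbon neighborhood. The band along $e$ is left alone if $s_e=0$, is given a full negative twist if $s_e=1$, and is deleted if $s_e=\infty$. Let $N(s)$ be the sutured complement of $\Sigma(s)$, and write $H(s)=H(N(s))$. Then $N(\infty,\infty,\infty)=Y(1)$.

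The meridian of a band meets the sutures twice. Applied to it, Theorem \ref{thm:ly} gives an exact triangle in which $s_e$ runs through $0,1,\infty$ and the other coordinates are fixed. Put
\[E_a=H(0,1,1),\qquad E_b=H(1,0,1),\qquad E_c=H(1,1,0),\]
and let
\[\rho=\rho_a+\rho_b+\rho_c:E_a\oplus E_b\oplus E_c\to H(1,1,1)\]
be the sum of the first maps in these triangles.

\begin{lemma}\label{lem:cone}
We have $\dim H(Y(1))=\dim\ker\rho+\dim\coker\rho$.
\end{lemma}

\begin{proof}
First, $H(s)=0$ whenever two coordinates of $s$ are zero. If the third is $0$ or $\infty$, then $\Sigma(s)$ is $T$ minus one or two disks, and these disks compress $R_+$. The remaining case follows from the exact triangle. Consequently, if one coordinate is zero, then the map changing another coordinate from $1$ to $\infty$ is an isomorphism.

Consider the maps
\[H(1,1,1)\xrightarrow{f}H(\infty,1,1)\xrightarrow{f'}H(\infty,\infty,1)\to H(\infty,\infty,\infty).\]
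By the previous paragraph and commutativity, they lie in exact triangles whose preceding maps can be identified with $\rho_a$, $f\rho_b$, and $f'f\rho_c$, respectively. Thus $\ker f=\im\rho_a$ and $\ker f'f=\im\rho_a+\im\rho_b$. The ranks of these three maps therefore add up to the rank of $\rho$, and
\[\dim H(\infty,\infty,\infty)=\dim H(1,1,1)+\sum_e\dim E_e-2\operatorname{rank}\rho.\qedhere\]
\end{proof}

We compute $\rho$ using convex surfaces. Let $\Gamma$ be a dividing set on $T$ with $p\in R_+$, meeting each edge $e$ in $2s_e$ points, where $s_e\in\{0,1\}$. After Legendrian realization, $\Theta$ has twisting $-s_e$ along $e$, so its ribbon is $\Sigma(s)$. Thus $N(s)$ is obtained from $M_1\sqcup M_2$ by gluing along $D_+$ and $D_-$. The $I$-invariant contact structure gives a map
\[H(M_1,\Gamma)\otimes H(M_2,\Gamma)\to H(s),\]
which is a composite of two invariant gluing maps.

For $s=(1,1,1)$, the set $\Gamma$ is determined by a chord diagram in each hexagon $D_\pm$. Assign weight $0$ to the diagram in which the three corners lie in different components of $R_+$. Assign weight $1$ to the three diagrams joining two corners, and weight $2$ to the one joining all three. Then $\Gamma$ is balanced exactly when the two weights sum to one.

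In that case $R_+$ is an annulus running parallel to an edge $e$ through one of the $D_\pm$, so $\Gamma$ is isotopic to $\gamma_e$. We denote the resulting map by
\[g_e^\pm:V_1(e)\otimes V_2(e)\to H(1,1,1).\]
The bypass triangles in $D_+$ and $D_-$ consist of basic slices, and are the two exact triangles used to define $L(M_j)$. By Lemma \ref{lem:sym}, it does not matter which is which. Let $F^\pm$ denote a tensor product $U\otimes_tW$ of the triangles of $M_1$ and $M_2$ in $D_\pm$.

\begin{lemma}\label{lem:rho}
For suitable scalars $t$ in each disk, the maps $g_e^\pm$ induce an isomorphism $F^+\oplus F^-\to H(1,1,1)$. Moreover, there are isomorphisms $E_e\cong V_1(e)\otimes V_2(e)$ under which
\[\rho_e=c_e^+g_e^++c_e^-g_e^-\]
for some nonzero scalars $c_e^\pm$.
\end{lemma}

\begin{proof}
First glue along $D_+$, keeping a diagram of weight $j$ on each copy of $D_-$. Apply Lemma \ref{lem:hexagon} and discard the unbalanced terms. For $j=2$ the resulting group is zero. For $j=0$ it is $F^+$. For $j=1$ it is $V_1(e)\otimes V_2(e')$, where $e$ and $e'$ correspond to the two diagrams on the copies of $D_-$.

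This last identification is a gluing map, so it commutes with bypasses in those copies. We may therefore apply Lemma \ref{lem:hexagon} again, now to $D_-$. This proves the first claim.

In the manifold defining $E_e$, each disk meets the sutures in four points. Applying Lemma \ref{lem:square} twice writes $E_e$ as a sum over four dividing sets. Only one of them is balanced, namely $\gamma_e$ with $e\subset R_+$. So the invariant gluing map $\iota_e:V_1(e)\otimes V_2(e)\to E_e$ is an isomorphism.

Now push a short subarc of $e$ across one of the two curves of $\gamma_e$. This stabilizes the Legendrian graph along $e$, with a sign determined by the choice of curve. The regions between the standard neighborhoods of the graph and of its two stabilizations are the bypass layers $\psi_\pm$ of Theorem \ref{thm:ly}; see \cite{evz}. After the push, the annulus $R_+$ runs through one of the two disks, again according to the choice of curve. By functoriality, $\psi_+\iota_e$ and $\psi_-\iota_e$ are thus $g_e^+$ and $g_e^-$, in some order and up to scalars. Theorem \ref{thm:ly} completes the proof.
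\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
The first assertion is Lemma \ref{lem:flip}. For the second, we compute the kernel and cokernel of
\[\rho:\bigoplus_eV_1(e)\otimes V_2(e)\to F^+\oplus F^-\]
using the band decompositions. The domain has a summand $E_{xy}$ for each pair of points $x\in L(M_1)$ and $y\in L(M_2)$ on the same edge. It is the tensor product of the fibers of the local systems at $x$ and $y$.

Follow both curves from that edge into one of the two faces. If they leave through the same side, at $x'$ and $y'$, then the relations in $F^\pm$ identify $E_{xy}$ with $E_{x'y'}$. If they leave through different sides, there are two possibilities. When $x$ is in the image of $u$ and $y$ is in the image of $w$, the relations kill $E_{xy}$. In the other case, $E_{xy}$ survives and is involved in no relation. The maps $u$ circle both faces in the same direction. Which case occurs thus depends only on whether $L(M_1)$ turns to the left or to the right of $L(M_2)$.

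It follows that $\rho$ is a direct sum of blocks, one for each maximal run along which a component $w_1$ of $L(M_1)$ and a component $w_2$ of $L(M_2)$ cross the same edges. Let $E$ be a vector space of dimension $m_1(w_1)m_2(w_2)$.

Suppose the run is finite and crosses $l$ edges. Its block is a map $E^l\to E^{l-1+d}$, where $d\in\{0,1,2\}$ is the number of surviving ends. It has the form of the incidence matrix of a path, with invertible entries. So it is surjective with kernel $E$ if $d=0$, an isomorphism if $d=1$, and injective with cokernel $E$ if $d=2$.

The cases $d=0$ and $d=2$ are exactly those in which the curves exchange sides along the run, that is, in which the corresponding lifts cross. Conversely, any two crossing lifts share a run, because the tree dual to the lifted triangulation is trivalent. The finite runs therefore contribute $i(L(M_1),L(M_2))$ to $\dim\ker\rho+\dim\coker\rho$.

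There is also one closed run for each common component $w$. Its block has the form of the incidence matrix of a cycle. Its kernel and cokernel have the same dimension, which is at most $m_1(w)m_2(w)$. Let $\eta$ be the sum of the dimensions of these kernels. Lemma \ref{lem:cone} then gives the formula.
\end{proof}

\end{document}
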